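\documentclass[a4paper]{amsart}

\usepackage{amsfonts,amsthm,amssymb,amsmath,mathrsfs}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{tm}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Algebraicity of Weil classes for a quartic CM field}
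\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the Weil classes are algebraic on every Abelian 8-fold of split
Weil type for the field $\QQ(\zeta_5)$. The cycles come from a complex on an
Abelian 4-fold, which we deform along quantum tori. It follows that the Hodge
conjecture holds for all powers of a very general member of this
8-dimensional family.
\end{abstract}

\section{Introduction}
Weil classes are the basic examples of Hodge classes on Abelian varieties that
are not polynomials in divisors. They are attached to an action of a CM field
$K$, and they have been studied mostly for imaginary quadratic $K$. In that
case Markman \cite{Ma1}, extending work that began with Schoen \cite{Sc1,Sc2},
proved their algebraicity for all 4-folds and for 6-folds of split type. The
case of split 8-folds is announced in \cite{O2}.
\par
Much less is known if $[K:\QQ]>2$. The first case beyond divisors is that of
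8-folds with an action of a quartic field. The Weil classes then have
codimension $2$, and the varieties depend on $8$ parameters. Schoen's cycles
for \'etale cyclic covers of curves of genus $3$ reach at most $6$ of these
parameters, and the Hodge conjecture for CM Abelian varieties (\cite{O1}, see
\cite{Mi}) gives a countable set of points. In \cite{Ma2}, Markman generalized
his secant sheaves to all CM fields, and he left open the problem of finding
such sheaves that deform. As far as we know, algebraicity beyond divisors has
not been proved for any complete family with $[K:\QQ]>2$.
\par
We prove it here for the split family of 8-folds for $\QQ(\zeta_5)$. We write
down a complex $F$ of three vector bundles and a skyscraper sheaf on an Abelian
4-fold $X$. It is symmetric under $-1_X$, so only the invariant part of
$\Ext^2(F,F)$ obstructs its symmetric deformations. This part is as small as
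Hodge theory allows if a $2\times 2$ determinant of theta series is non-zero,
and we check that it is. Then $F$ deforms over an 8-dimensional family of
noncommutative tori, and it gives cycles on all the 8-folds.
\par
The passage from $F$ to a complex on an 8-fold is Markman's construction,
written in coordinates. The use of a finite group to cut down obstructions is
also his (with groups of translations, see also \cite{Pe}), and our lifting
argument is a variant of semiregularity \cite{Bl,BF}. Quantum tori appear as
deformations of Abelian varieties in \cite{Man,So,BBP}, and the description of
bundles by isotropic sublattices comes from mirror symmetry \cite{PZ,Fu}. The
proof of the theorem uses no result of \cite{Ma1,Ma2,O1,O2}.

\section{Abelian 8-folds of Weil type and skew period matrices}
We fix the terminology (see \cite{We} and \cite[\S 4]{De}), state the theorem,
and reduce it to an infinitesimal problem.
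\par
Let $K$ be a CM field, and let $A$ be a complex Abelian variety with an
embedding $K\to\End^0(A)$ and a polarization $\Xi$ such that
$\Xi(ax,y)=\Xi(x,\bar a y)$ for $a\in K$. It is of Weil type if all embeddings
$\sigma:K\to\CC$ have the same multiplicity $n$ in the tangent space $T_0A$.
Then
\[
W(A)=\wedge^{2n}_K H^1(A,\QQ)\subset H^{2n}(A,\QQ)
\]
consists of Hodge classes, the Weil classes. Its complexification is the sum of
the lines $\wedge^{2n}H^1_\sigma$, where $H^1_\sigma\subset H^1(A,\CC)$ is the
eigenspace for $\sigma$. We call $A$ split if $H_1(A,\QQ)$ contains a
$\Xi$-isotropic $K$-subspace of dimension $n$.
\par
From now on $\zeta$ is a primitive fifth root of unity, $K=\QQ(\zeta)$ and
$n=2$.
\begin{tm}\label{main}
Let $A$ be an Abelian $8$-fold of split Weil type for $\QQ(\zeta)$. Then
$W(A)$ is spanned by classes of algebraic cycles.
\end{tm}
\begin{cor}
Suppose in addition that the special Mumford--Tate group of $A$ is the whole
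special unitary group, as it is for very general $A$ (see \cite{Ma2}). Then the
Hodge conjecture holds for all powers of $A$.
\end{cor}
\begin{proof}
Over $\CC$ the group is $SL_4\times SL_4$, and $H^1(A,\CC)$ is the sum of the
two standard representations and their duals. By the first fundamental theorem
of invariant theory, the invariants in $H^*(A^m,\CC)$ are generated by
contractions and determinants. The contractions have degree $2$, so they are
combinations of divisors. The determinants span the subspaces
$\wedge^4H^1_\sigma\otimes \mathrm{Sym}^4\CC^m$, and these are spanned by
pull-backs of $\wedge^4H^1_\sigma$ under homomorphisms $A^m\to A$.
\end{proof}
\begin{cor}
Let $A'$ be an Abelian $6$-fold and $A''$ an Abelian surface, both with an
action of $K$, such that every $\sigma$ has multiplicity $2$ in
$T_0(A'\times A'')$. Then $W(A'\times A'')$ is spanned by algebraic classes,
and $\wedge^3_KH^1(A',\QQ)\subset H^3(A',\QQ)$ is supported on a divisor.
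\end{cor}
\begin{proof}
We adjust the discriminant as in \cite{Sc2}. Take $\zeta$-invariant
polarizations on the factors. The Hermitian form of the product has signature
$(2,2)$ at both real places, so its determinant is totally positive. Rescaling
the polarization of $A''$ by a totally positive number, we make the determinant
$1$. Then the product is split by Landherr's theorem \cite[\S 4]{De}. A
non-zero Weil class maps $H^3(A'')$ onto $\wedge^3_KH^1(A')$. Restricting its
cycle to $A'\times C$ for a smooth ample curve $C\subset A''$, we get a
$5$-dimensional cycle that maps $H^1(C)$ onto the same space.
\end{proof}
\begin{rem}
The field $K$ contains no imaginary quadratic field, so the results known for
such fields do not apply to $W(A)$. We prove nothing for the general member of
a non-split family, or for other CM fields.
\end{rem}
\par
Let us describe the family. Put $\delta=\zeta-\zeta^{-1}$ and
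$\delta'=\zeta^2-\zeta^{-2}$. We use the embeddings and the constants
\begin{gather*}
\sigma_1(\zeta)=e^{2\pi i/5},\quad \sigma_2(\zeta)=e^{6\pi i/5},\qquad
\beta_1=2\pi/5,\quad \beta_2=\pi/5,\\
s_\nu=\sin\beta_\nu,\quad c_\nu=\cos\beta_\nu,\qquad r_1=s_1c_2,\quad r_2=c_1s_2.
\end{gather*}
Note that $\sigma_\nu(\zeta)\in e^{i\beta_\nu}\RR$,
$\sigma_\nu(\delta')\in i\RR_{>0}$ and $r_1>r_2>0$. Let
\[
\Gamma=\ZZ[\zeta]\oplus\delta\ZZ[\zeta]\subset K^2,\qquad
V=\Gamma\otimes\RR=\CC^2\oplus\CC^2,\qquad V^*_\CC=\Hom(\Gamma,\CC),
\]
where $\sigma_\nu$ gives the $\nu$-th summand of $V$. We drop the index $\nu$
when we work in one summand. Let $U_\nu\subset V^*_\CC$ be the space of
$\CC$-linear forms on the $\nu$-th summand, so that
$V^*_\CC=U_1\oplus\bar U_1\oplus U_2\oplus\bar U_2$.
\par
A form $\omega\in\wedge^2V^*_\CC$ with non-degenerate imaginary part defines a
complex torus
\[
A_\omega=V^*_\CC/\Lambda,\qquad
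\Lambda=\Gamma\oplus\Gamma^*\ni(\gamma,\lambda)\mapsto\omega(\gamma,\cdot)+\lambda.
\]
For $\rho\in\End_\RR(V)\otimes\CC$ we define
$\Omega_\rho\in\wedge^2\Lambda^*\otimes\CC=H^2(A_\omega,\CC)$ by
\[
\Omega_\rho\bigl((x,\lambda),(y,\lambda')\bigr)=\lambda(\rho y)-\lambda'(\rho x).
\]
Inside the $28$-dimensional space $\wedge^2V^*_\CC$ we have the $8$-dimensional
subspace
\[
\hh=(U_1\wedge\bar U_1)\oplus(U_2\wedge\bar U_2)
=\{\omega:\ \omega(ax,y)=\omega(x,\bar ay)\ \text{for}\ a\in K\}
\]
and its convex open subset
$\DD=\{\omega\in\hh:\ \im\omega(\delta'x,x)>0\ \text{for}\ x\ne0\}$.
\par
For $\omega\in\DD$, the rule $a(\gamma,\lambda)=(a\gamma,\lambda\circ\bar a)$
defines an action of $\ZZ[\zeta]$ on $A_\omega$. The form $\omega(\delta'x,y)$
is symmetric with positive imaginary part, so a multiple of
$\Omega_{1/\delta'}$ is a polarization, and $A_\omega$ is of split Weil type.
Conversely, let $A$ be of split Weil type. Write $H_1(A,\QQ)$ as a sum of two
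isotropic $K$-subspaces, and identify them with $\Gamma\otimes\QQ$ and its dual
so that the polarizations correspond. By the Riemann relations, $A$ is then
$K$-isogenous to some $A_\omega$ with $\omega\in\DD$.
\par
Let $J_\nu$ be multiplication by $i$ on the $\nu$-th summand of $V$, and zero
on the other. Define $n_\nu\in\End_\RR(V)\otimes\CC$ by the condition that, for
all real $\alpha$,
\begin{equation}\label{n}
e^{i\alpha}n_\nu+e^{-i\alpha}\bar n_\nu\quad\text{is the map}\quad
x\mapsto -ie^{i(\beta_\nu+\alpha)}\bar x
\end{equation}
on the $\nu$-th summand, and zero on the other. Composition with $n_\nu$ maps
$U_\nu$ isomorphically to $\bar U_\nu$ and kills the other three summands of
$V^*_\CC$. Put $\theta_\nu=\Omega_{J_\nu}$ and $\psi_\nu=\Omega_{n_\nu}$. The
classes $\theta_\nu$ are invariant under the unitary group, and $\psi_\nu$ is a
non-degenerate element of $\wedge^2H^1_{\bar\sigma_\nu}$. Thus
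$\psi_1^2,\bar\psi_1^2,\psi_2^2,\bar\psi_2^2$ form a basis of
$W(A_\omega)\otimes\CC$. The class that we shall realize is
\[
\kappa=\sqrt5\,(\psi_1^2+\bar\psi_1^2-\psi_2^2-\bar\psi_2^2)
-2(r_1\theta_1+r_2\theta_2)^2-2(r_2\theta_1+r_1\theta_2)^2.
\]
\par
Fix $\omega_0\in\DD$. By a \emph{lift} of $\omega_0$ we mean an Artin local
$\CC$-algebra $R$ with a form $\omega\in\wedge^2V^*_\CC\otimes R$ that reduces
to $\omega_0$. The same formula defines a deformation $A_\omega$ of
$A_{\omega_0}$ over $R$. By GAGA it is a smooth proper $R$-scheme, possibly not
projective, and perfect complexes on it are algebraic.
\begin{lem}\label{hodge}
Let $(R,\omega)$ be a lift. If $A_\omega$ carries a perfect complex whose
restriction to $A_{\omega_0}$ has $\ch_2$ equal to a non-zero multiple of
$\kappa$, then $\omega\in\hh\otimes R$.
\end{lem}
\begin{proof}
For a perfect complex on a smooth proper $R$-scheme, the topological class
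$\ch_p$ of its restriction to the closed fiber lies in the $p$-th step of the
Hodge filtration of the relative de Rham cohomology (\cite{Pr}, see also
\cite{Bl}). So $\kappa\in\wedge^4\Lambda^*\otimes R$ vanishes on four vectors
as soon as three of them lie in the kernel $\{(x,-\omega(x,\cdot))\}$ of
$\Lambda\otimes R\to V^*_\CC\otimes R$.
\par
On this kernel $\Omega_\rho$ restricts to $-\rho\omega$, where
$(\rho\omega)(x,y)=\omega(\rho x,y)+\omega(x,\rho y)$. The contraction of
$\Omega_\rho$ with $(0,\ell)$ is $\ell\circ\rho$. Taking $(0,\ell)$ with
$\ell\in U_1$ as the fourth vector, we obtain
\[
\sqrt5\,(\ell\circ n_1)\wedge n_1\omega=2i\,\ell\wedge D\omega,\qquad
D=(r_1^2+r_2^2)J_1+2r_1r_2J_2.
\]
We grade forms by their degrees in $U_1,\bar U_1,U_2,\bar U_2$. The left side
has degree at least $2$ in $\bar U_1$. Let $\omega'$ be the component of
$\omega$ in one of
\[
U_1\wedge U_2,\quad U_1\wedge\bar U_2,\quad \bar U_1\wedge U_2,\quad
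\bar U_1\wedge\bar U_2,\quad \wedge^2U_2,\quad \wedge^2\bar U_2.
\]
On these spaces $D$ acts by the non-zero scalars $\pm i(r_1\pm r_2)^2$ and
$\pm4ir_1r_2$. Hence $\ell\wedge\omega'=0$ for all $\ell\in U_1$, and
$\omega'=0$ because $\dim U_1=2$. Exchanging the indices $1$ and $2$, we see
that the components in $\wedge^2U_1$ and $\wedge^2\bar U_1$ vanish too.
\end{proof}
Let $R_m$ be the ring of the $m$-th infinitesimal neighborhood of $\omega_0$ in
$\DD$, and let $\omega_m\in\hh\otimes R_m$ be the tautological lift.
\begin{lem}\label{alg}
Suppose that there is a compatible system of perfect complexes $\GG_m$ on the
$A_{\omega_m}$ such that $\ch_2(\GG_0)$ is a non-zero multiple of $\kappa$.
Then Theorem \ref{main} holds.
\end{lem}
\begin{proof}
The quotient $S$ of $\DD$ by a neat congruence subgroup of the special unitary
group is a smooth connected quasi-projective variety. The $A_\omega$ form a
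projective Abelian scheme over $S$ (\cite[\S 4]{De}), and $\kappa$ is a flat
section of its cohomology. Let $s_0\in S$ be the image of $\omega_0$. By
Grothendieck's existence theorem for perfect complexes
\cite[Proposition 3.6.1]{Li}, the $\GG_m$ come from a perfect complex over
$\widehat\OO_{S,s_0}$. This complex is defined over a finitely generated
subalgebra, hence over an irreducible variety $S'$ that dominates $S$ and has a
distinguished point above $s_0$. Its $\ch_2$ is a flat section over $S'$, so it
is the same multiple of $\kappa$ everywhere. Thus this multiple is algebraic
over a dense open subset of $S$, and by specialization on every fiber.
\par
The complex span of the algebraic classes of $A_\omega$ is stable under
$a\in\ZZ[\zeta]$. On the four classes $\psi_\nu^2,\bar\psi_\nu^2$, the element
$a$ acts by the four characters $\sigma(a)^4$. These differ from each other and
from the characters of $\theta_1^2,\theta_1\theta_2,\theta_2^2$. So all four
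classes lie in the span.
\end{proof}

\section{Four isotropic lattices and a complex on an Abelian 4-fold}
In this section we construct $X$ and $F$, and we reduce a bound for
$\Ext^2(F,F)$ to a computation at one point of $X$.
\par
Let $\oo$ be the ring of integers of $\QQ(\sqrt5)$. Consider the primitive
sublattices
\[
\Gamma_4=\oo\oplus\delta^2\oo,\qquad \Gamma_2=\delta\oo\oplus\delta\oo,\qquad
\Gamma_1=\zeta\Gamma_4,\qquad \Gamma_3=\zeta\Gamma_2
\]
of $\Gamma$. In each summand of $V$, the space $L_j=\Gamma_j\otimes\RR$ is
$e^{i\alpha_j}\RR^2$, where
\[
(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=(\beta,\ \pi/2,\ \beta+\pi/2,\ \pi).
\]
The $L_j$ are pairwise transversal. Put $G_{ij}=\Gamma/(\Gamma_i+\Gamma_j)$.
\begin{lem}\label{groups}
We have $G_{12}=G_{34}=0$ and $G_{13}\cong G_{24}\cong(\ZZ/2)^4$. The groups
$G_{23}$ and $G_{14}$ are identified with $\ZZ[\zeta]/(\delta)=\ZZ/5$ by
sending $(a,\delta b)\in\Gamma$ to $a$ and to $b$, respectively.
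\end{lem}
\begin{proof}
This follows from
\[
\oo+\zeta\oo=\zeta\oo+\delta\oo=\oo+\zeta\delta\oo=\ZZ[\zeta],\qquad
\oo+\delta\oo=\oo+2\zeta\oo.\qedhere
\]
\end{proof}
Let $Z^{(1)},Z^{(2)}$ be complex symmetric $2\times2$ matrices with positive
imaginary parts, to be chosen in Section \ref{theta}. We take
\[
\omega_0(x,y)=\sum_{\nu=1}^2\ \sum_{a,b=1}^2 Z^{(\nu)}_{ab}\,
\im\bigl(x^{(\nu)}_a\,\overline{y^{(\nu)}_b}\bigr).
\]
Then $\omega_0\in\DD$, and $\omega_0$ vanishes on each $L_j$. We write
$M=\Gamma_4$ and $N=\Gamma_3$, so that $\Gamma=M\oplus N$, and we put
$\ee(t)=e^{2\pi it}$.
\par
For a lift $(R,\omega)$, let $\BB_\omega$ be the $R$-algebra of series
$\sum_{x\in\Gamma}c_xu_x$, $c_x\in R$, that are supported on finitely many
cosets of $M$ and decay faster than any exponential on each coset. The product
is given by
\begin{equation}\label{qt}
u_xu_y=\ee\bigl(\tfrac12\omega(x,y)\bigr)u_{x+y}.
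\end{equation}
It converges, because $\omega$ is nilpotent on $M\times M$ and so the factor in
(\ref{qt}) grows at most exponentially on a pair of cosets. The algebra
$\BB_\omega$ is free over $R$, and it has the involution $\iota(u_x)=u_{-x}$.
\par
Put $\BB=\BB_{\omega_0}$ and $T=\Hom(M,\CC^*)$. Then $\BB=\OO(T)\rtimes N$,
where $\OO(T)$ is the ring of holomorphic functions and $n\in N$ acts as the
translation by $\ee(\omega_0(n,\cdot))$. The quotient $X=T/N$ is an Abelian
4-fold, since the form $\omega_0(\zeta\delta m,m')$ on $L_4$ is symmetric with
positive imaginary part. The involution $\iota$ corresponds to $-1_X$.
\par
We identify a coherent sheaf on $X$ with the $\BB$-module of its sections over
$T$. Since $T$ is Stein, this is an exact functor, and a vector bundle $E$
gives a finitely generated projective $\OO(T)$-module. The Koszul complex of
$N\cong\ZZ^4$ then resolves $E$ by finitely generated projective $\BB$-modules,
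and both $\Ext^*_X(E,E')$ and $\Ext^*_\BB(E,E')$ are equal to
$H^*(N,\Hom_{\OO(T)}(E,E'))$. Hence bounded complexes of coherent sheaves give
perfect complexes of $\BB$-modules with the same Ext groups.
\par
For $j=1,2,3$, let $p_j:V\to L_4$ be the projection along $L_j$. Put
$M_j=p_j\Gamma\supset M$ and $T_j=\Hom(M_j,\CC^*)$. We define a $\BB$-module
$E_j$ as the space $\OO(T_j)$ of Laurent series in $z^m$, $m\in M_j$, with the
action
\begin{equation}\label{act}
u_xz^m=\ee\bigl(\omega_0(x,m)+\tfrac12\omega_0(x,p_jx)\bigr)z^{m+p_jx}.
\end{equation}
This respects (\ref{qt}), because
$\omega_0(p_jx,y)+\omega_0(x,p_jy)=\omega_0(x,y)$. As a sheaf, $E_j$ is the
direct image of a line bundle under the isogeny $T_j/N\to X$. Its rank is
$|M_j/M|=|G_{j4}|$, that is $5$, $16$, $1$, and $E_3=\OO_X$. As a module it is
generated by $1$, with the relations $u_\gamma1=1$ for $\gamma\in\Gamma_j$. In
the coordinate $w\in\Hom(M,\CC)$ near $0\in X$ it has a frame $\epsilon_x$,
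$x\in G_{j4}$, defined by $z^{p_jx}=\ee(w(p_jx))\epsilon_x$.
\par
Let $E_4$ be the skyscraper sheaf at $0\in X$. For the moment $\iota$ acts by
$z^m\mapsto z^{-m}$ on $E_1,E_2,E_3$, and trivially on the stalk of $E_4$. For
$i<j\le3$ and $m\in L_4$ we put
\[
q_{ij}(m)=\sum_\nu\frac{\sin\alpha_i\sin\alpha_j}{\sin(\alpha_j-\alpha_i)}\,
Z[m],\qquad Z[m]={}^tm\,Z\,m.
\]
The coefficient is $\tan\beta$ for $q_{12}$ and $\cot\beta$ for $q_{23}$. In
all cases $\im q_{ij}$ is positive definite.
\begin{lem}\label{ext}
(1) The space $\Ext^q(E_j,E_j)$ has dimension $\binom4q$, and $\iota$ acts on
it by $(-1)^q$.
\par
(2) Let $i<j$. Then $\Ext^q(E_i,E_j)=0$ for $q>0$, and $\Hom(E_i,E_j)$ is the
space of functions $\varphi$ on $G_{ij}$, on which $\iota$ acts through $-1$ on
$G_{ij}$. For $j\le3$, the map attached to $\varphi$ is
\begin{equation}\label{hom}
\epsilon_x\mapsto\sum_{y\in\Gamma/\Gamma_j}\varphi(y)\,
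\ee\bigl(\tfrac12q_{ij}(m)+w(m)\bigr)\,\epsilon_{x+y},\qquad m=p_j(x+y)-p_ix.
\end{equation}
\end{lem}
\begin{proof}
Both statements are clear for $j=4$. Let $j\le3$. A homomorphism $E_i\to E_j$
is the same as a $\Gamma_i$-invariant element of $E_j$.
\par
For $\gamma\in\Gamma_j$ we have $u_\gamma z^m=\ee(\omega_0(\gamma,m))z^m$, and
$\im\omega_0$ is a perfect pairing of $L_j$ with $L_4$. So $E_j$ is simple. By
\cite[Theorem 5.8]{Mu}, a simple direct image of a line bundle under an isogeny
has a homogeneous endomorphism bundle, with $h^q=\binom4q$. Thus the split
injection $H^q(\OO_X)\to\Ext^q(E_j,E_j)$ is bijective, which gives (1).
\par
Let $i<j$. The bilinear form of $q_{ij}$ is $q_{ij}(m',m)=\omega_0(m'_i,m)$,
where $m'_i$ is the first component of $m'$ in $V=L_i\oplus L_j$. For
$m'=p_jx-p_ix$ this component is $x-p_ix$, so
\begin{equation}\label{polar}
\omega_0(x,m)=q_{ij}(p_jx-p_ix,\ m)\qquad(x\in V,\ m\in L_4).
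\end{equation}
By (\ref{act}) and (\ref{polar}), the $\Gamma_i$-invariant elements of $E_j$
are the convergent series
\[
\sum_{y\in\Gamma/\Gamma_j}\varphi(y)\,\ee\bigl(\tfrac12q_{ij}(p_jy)\bigr)z^{p_jy}
\]
with $\varphi$ a function on $G_{ij}$. Applying $u_x$ and using (\ref{polar})
again, we get (\ref{hom}).
\par
Finally, let $N'\subset N$ be a subgroup of finite index with $p_iN'$ and
$p_jN'$ contained in $M$. On $T/N'$ the bundle $\mathcal{H}om(E_i,E_j)$ is a
sum of line bundles, whose factors of automorphy are constant multiples of
$z^{p_jn-p_in}$. They have the same Chern class. It is non-degenerate, as
$p_j-p_i$ is injective on $L_3$. One of these line bundles has a section, so
all are ample and have no higher cohomology.
\end{proof}
Now we multiply the action of $\iota$ on $E_3$ and on $E_4$ by $-1$, and we
denote $\iota$-invariant parts by $+$. For $i\le2<j$, the space
$\Hom(E_i,E_j)^+$ then consists of the odd functions on $G_{ij}$. By Lemma
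\ref{groups},
\begin{equation}\label{dims}
\begin{array}{c|cccccc}
ij&12&23&34&13&24&14\\ \hline
\dim\Hom(E_i,E_j)^+&1&2&1&0&0&2
\end{array}
\end{equation}
Let $f:E_1\to E_2$ be attached to the function $1$. Let $g:E_2\to E_3$ be
attached to the odd function $\varphi$ on $G_{23}=\ZZ/5$ with $\varphi(1)=1$
and $\varphi(2)=0$, and let $h:E_3\to E_4$ be the evaluation. By (\ref{dims})
we have $gf=0$ and $hg=0$. We obtain an $\iota$-equivariant complex
\[
F=\bigl[\,E_1\xrightarrow{\ f\ }E_2\xrightarrow{\ g\ }E_3\xrightarrow{\ h\ }E_4\,\bigr],
\]
with $E_4$ in degree $0$.
\par
In our frames $f$ and $g$ are matrices of functions of $w$. An odd function $k$
on $G_{14}$ gives a vector $\sum k(x)\epsilon_x$ in the fiber of $E_1$ at $0$,
also denoted by $k$. On the $2$-dimensional space of these vectors we consider
the map
\begin{equation}\label{Phi}
\Phi(k)=\sum_{a,b}\frac{\partial g}{\partial w_a}(0)\,
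\frac{\partial f}{\partial w_b}(0)\,k\ dw_a\wedge dw_b\ \in\ \wedge^2T_0^*X.
\end{equation}
\begin{prop}\label{bound}
If $\Phi$ is injective, then $\dim\Ext^2(F,F)^+\le20$.
\end{prop}
\begin{proof}
Put $e_q=\dim\Ext^q(F,F)^+$. Since $\iota$ acts trivially on the holomorphic
$4$-form, Serre duality preserves invariant parts, and $e_q=e_{4-q}$. In the
spectral sequence
\[
\mathrm{E}_1^{p,q}=\bigoplus_{j-i=p}\Ext^q(E_i,E_j)^+\Longrightarrow\Ext^{p+q}(F,F)^+,
\]
the non-zero terms are the following, by Lemma \ref{ext}, (\ref{dims}) and
duality:
\[
\begin{array}{c|ccccccc}
(p,q)&(0,0)&(1,0)&(3,0)&(0,2)&(-3,4)&(-1,4)&(0,4)\\ \hline
\dim&4&4&2&24&2&4&4
\end{array}
\]
Hence $2e_0-2e_3+e_2=20$. The differential
$\mathrm{E}_1^{0,0}\to\mathrm{E}_1^{1,0}$ has rank $3$, because $f,g,h\ne0$. So
does its dual $\mathrm{E}_1^{-1,4}\to\mathrm{E}_1^{0,4}$. Thus $e_0=1$ and
$e_3\le1+\dim\mathrm{E}_\infty^{3,0}$. It remains to show that
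$\Hom(E_1,E_4)^+$ maps to zero in $\Ext^3(F,F)$.
\par
Let $F'=[E_1\to E_2\to E_3]$, in degrees $-3,-2,-1$. We have a triangle
\[
E_4\longrightarrow F\longrightarrow F'\xrightarrow{\ h\ }E_4[1].
\]
The map in question factors through $\Ext^3(F',E_4)^+$, which equals
$\Hom(E_1,E_4)^+$ by (\ref{dims}) and is dual to the space of the vectors $k$.
The classes $\xi\circ h$ with $\xi\in\Ext^2(E_4,E_4)=\wedge^2T_0X$ become zero
on $F$. So it is enough to see that they span $\Ext^3(F',E_4)^+$.
\par
This is a local question. Resolve $E_4$ near $0$ by the Koszul complex
$(\Omega^\bullet,\partial)$, where $\partial$ is the contraction with
$\sum w_a\partial/\partial w_a$. Lift $h$ to maps $h_1:E_2\to\Omega^1$ and
$h_2:E_1\to\Omega^2$ with $\partial h_1=g$ and $\partial h_2=h_1f$. Then
$\xi\circ h$ is the linear form $k\mapsto\pm\langle\xi,h_2(0)k\rangle$. We have
$h_1(0)=dg(0)$. Also $f(0)k=0$, because $\iota$ acts trivially on the fiber of
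$E_2$ at $0$ and by $-1$ on $k$. The linear part of $\partial h_2k=h_1fk$ is
therefore
\[
\partial\bigl(h_2(0)k\bigr)=\sum_{a,b}w_b\,\frac{\partial g}{\partial w_a}(0)\,
\frac{\partial f}{\partial w_b}(0)\,k\ dw_a.
\]
Applying $d$, we get $2h_2(0)k=-\Phi(k)$, and the assertion follows.
\end{proof}

\section{Deformations along quantum tori}
We now pass from $F$ to the 8-folds. The first step turns a deformation of $F$
as a module into a complex on a commutative torus.
\begin{lem}\label{transform}
Let $(R,\omega)$ be a lift, and let $P$ be a bounded complex of finitely
generated projective $\BB_\omega$-modules with $P\otimes_R\CC$
quasi-isomorphic to $F$. Then $P$ defines a perfect complex $\GG(P)$ on
$A_\omega$, compatibly with base change in $R$.
\end{lem}
\begin{proof}
Let $\tilde A=\Hom(\Gamma,\CC^*)$, with structure sheaf
$\OO_{\tilde A}\otimes R$ and tautological character $\chi$. Then
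$A_\omega=\tilde A/\Gamma$, where $\gamma$ acts as the translation $t_\gamma$
by $\ee(\omega(\gamma,\cdot))$. Let $\mathscr{B}$ be the sheaf of algebras on
$\tilde A$ associated with
\[
U\mapsto\bigoplus_{n\in N}\bigl(\OO(T\times U)\otimes R\bigr)u_n,
\]
with the product (\ref{qt}) and with $\OO(U)$ central. It contains
$\BB_\omega$, and there is a second homomorphism
$\alpha:\BB_\omega\to\mathscr{B}$, $u_x\mapsto\chi(x)u_x$. We put
\[
\EE=\Hom_{\BB_\omega}\bigl(P,\ \mathscr{B}\otimes_{\BB_\omega}P\bigr).
\]
Here the tensor product is formed with the inclusion, and $\BB_\omega$ acts on
it from the left through $\alpha$. This is a bounded complex of
$\OO_{\tilde A}\otimes R$-modules, flat over $R$.
\par
For a $\BB$-module $E$, let $E^\chi$ be the module on which $u_x$ acts as
$\chi(x)u_x$. For a sheaf on $X$, this amounts to a translation by $\chi|_M$
and a twist by the flat line bundle $\chi|_N$. As $T\times U$ is Stein for
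Stein $U$, the comparison of Ext groups in Section 3 shows that
$\EE_0=\EE\otimes_R\CC$ is the relative $R\Hom$, for
$X\times\tilde A\to\tilde A$, from $F$ to the family $F^\chi$. So $\EE_0$ is
perfect. By flatness $\EE$ has a finite filtration with quotients $\EE_0$, so
its cohomology is coherent. Since its derived restriction $\EE_0$ is perfect,
$\EE$ is perfect.
\par
By (\ref{qt}) we have $t_\gamma^*\alpha(b)=u_\gamma\alpha(b)u_\gamma^{-1}$.
Hence $\phi\mapsto u_\gamma^{-1}t_\gamma^*\phi$ defines an action of $\Gamma$
on the complex $\EE$, up to the constant cocycle of (\ref{qt}). Thus $\EE$ is a
twisted perfect complex on $A_\omega$. The twist cancels in
$\GG(P)=R\mathcal{H}om(\EE,\EE)$.
\end{proof}
\begin{lem}\label{chern}
The restriction $\GG_0$ of $\GG(P)$ to $A_{\omega_0}$ has
$\ch_2(\GG_0)=320\,\kappa$.
\end{lem}
\begin{proof}
Let $\EE_{ij}$ be the twisted complex with fibers $R\Hom(E_i,E_j^\chi)$. In the
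Grothendieck group of twisted complexes we have
$\EE_0=\sum(-1)^{i+j}\EE_{ij}$. We write $\chi=\ee(\xi)$ with $\xi\in V^*_\CC$,
and $E^\xi$ for $E^\chi$.
\par
If $\xi$ vanishes on $L_j$, there is a linear automorphism $a^j_\xi$ of $E_j$,
holomorphic in $\xi$, with
\begin{equation}\label{comm}
a^j_\xi\,u_x=\ee(\xi(x))\,u_x\,a^j_\xi,\qquad a^j_{\xi+\xi'}=a^j_\xi a^j_{\xi'}.
\end{equation}
For $j\le3$ it multiplies $z^m$ by $\ee(\xi(m))$. For $j=4$ it multiplies the
value at the point $n\cdot1\in T$ by $\ee(\xi(n))$, for $n\in N$. It gives an
isomorphism $E_j\to E_j^\xi$.
\par
Thus $E_j^\xi$ depends only on $\xi|_{L_j}$. For $j\le3$ it is the twist of
$E_j$ by a flat line bundle, and the homogeneous bundle $\mathcal{E}nd(E_j)$
becomes acyclic after all but finitely many twists in $\mathrm{Pic}^0X$. For
$j=4$ it is the skyscraper sheaf at a point moving in $X$. In both cases
$\EE_{jj}$ is supported in codimension $4$, so it does not contribute to
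$\ch_2(\GG_0)$.
\par
Let $i\ne j$, and let $\rho_{ij}\in\End_\RR(V)$ be $1$ on $L_i$ and $-1$ on
$L_j$. Write $\xi=\xi'+\xi''$ with $\xi''=\frac12\xi\circ(1+\rho_{ij})$. Then
$\xi'$ vanishes on $L_i$ and $\xi''$ on $L_j$. The map
$\phi\mapsto a^j_{\xi''}\circ\phi\circ a^i_{\xi'}$ identifies
$\Ext^*(E_i,E_j)$ with $\Ext^*(E_i,E_j^\xi)$. So $\EE_{ij}$ is a twisted vector
bundle of rank $|G_{ij}|$, in degree $0$ or $4$, with a trivialization over
$V^*_\CC$. By (\ref{comm}), in this trivialization $(\gamma,\lambda)\in\Lambda$
acts by a constant matrix times $\ee(-\xi''(\gamma))$.
\par
It follows that $\EE_{ij}^\vee\otimes\EE_{i'j'}$ has factors of automorphy
$\ee(-\xi(\rho\gamma))$ times constant matrices, where
$\rho=\frac12(\rho_{i'j'}-\rho_{ij})$. In the real coordinates
$\xi=\omega_0(v,\cdot)+\lambda$, the scalar $1$-form $2\pi i\,(d\xi)(\rho v)$
defines a connection on this bundle. Since $\rho\omega_0=0$, its curvature is
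$\pm2\pi i\,\Omega_\rho$. Hence the Chern character is
$|G_{ij}||G_{i'j'}|\exp(\pm\Omega_\rho)$.
\par
Put $\Omega_{ij}=\Omega_{\rho_{ij}}$ and $m_{ij}=(-1)^{i+j}|G_{ij}|$. We have
$\Omega_{ji}=-\Omega_{ij}$ and $\sum_{i\ne j}m_{ij}=40$. Therefore
\begin{equation}\label{ch2}
\ch_2(\GG_0)=\frac18\sum_{i\ne j,\ i'\ne j'}m_{ij}m_{i'j'}(\Omega_{i'j'}-\Omega_{ij})^2
=20\sum_{i<j}m_{ij}\Omega_{ij}^2.
\end{equation}
In each summand of $V$, with $\vartheta=\alpha_j-\alpha_i$,
\[
\rho_{ij}(x)=\frac{i}{\sin\vartheta}
\bigl(x\cos\vartheta-e^{i(\alpha_i+\alpha_j)}\bar x\bigr).
\]
By (\ref{n}) we get $\Omega_{ij}=Y_1/\sin\vartheta_1+Y_2/\sin\vartheta_2$, with
the following values, where $\mu=\psi+\bar\psi$ and $\mu'=i(\psi-\bar\psi)$:
\[
\begin{array}{c|cccccc}
ij&12&34&23&14&13&24\\ \hline
\sin\vartheta&c&c&s&s&1&1\\
Y&s\theta+\mu'&s\theta-\mu'&c\theta-\mu&-c\theta-\mu&-s\mu+c\mu'&-s\mu-c\mu'
\end{array}
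\]
As $4c_1c_2=1$ and $4s_1s_2=\sqrt5$, we have
$|G_{ij}|=16\sin^2\vartheta_1\sin^2\vartheta_2$ in all cases. So
\begin{align*}
\frac1{32}\sum_{i<j}m_{ij}\Omega_{ij}^2
={}&(s_1\mu_1+s_2\mu_2)^2+(c_1\mu'_1+c_2\mu'_2)^2\\
&-(r_1\theta_1+r_2\theta_2)^2-(c_2\mu'_1+c_1\mu'_2)^2\\
&-(r_2\theta_1+r_1\theta_2)^2-(s_2\mu_1+s_1\mu_2)^2.
\end{align*}
Now $s_1^2-s_2^2=c_2^2-c_1^2=\sqrt5/4$ and
$\mu^2-\mu'^2=2(\psi^2+\bar\psi^2)$. The right side is therefore $\kappa/2$,
and (\ref{ch2}) gives the assertion.
\end{proof}
\begin{prop}\label{deform}
If $\dim\Ext^2(F,F)^+\le20$, then Theorem \ref{main} holds.
\end{prop}
\begin{proof}
Put $\BB'_\omega=\BB_\omega\rtimes\langle\iota\rangle$. Since $2$ is
invertible, $F$ is represented by a bounded complex $P_0$ of finitely generated
projective $\BB'_{\omega_0}$-modules, and the endomorphism complex of $P_0$ has
cohomology $\Ext^*(F,F)^+$.
\par
Let $(R',\omega')\to(R,\omega)$ be a surjection of lifts whose kernel $I$ is
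killed by the maximal ideal. Let $P$ be a deformation of $P_0$ over
$\BB'_\omega$. Its terms lift to projective $\BB'_{\omega'}$-modules, by
lifting idempotents. Lift the differential arbitrarily. Its square defines a
class
\[
o(\omega')\in\Ext^2(F,F)^+\otimes I,
\]
which vanishes if and only if $P$ lifts to a complex over $\BB'_{\omega'}$. This
class is functorial in the surjection. For the dual numbers it gives a linear
map
\[
\ev:\wedge^2V^*_\CC\longrightarrow\Ext^2(F,F)^+,\qquad \eta\mapsto o(\omega_0+\varepsilon\eta).
\]
Functoriality for the three maps from $R'\times_RR'$ to $R'$, $R'$ and
$\CC\oplus I$ (the last is the residue plus the difference) shows that
\begin{equation}\label{affine}
o(\omega'+\eta)=o(\omega')+\ev(\eta)\qquad\text{for}\quad
\eta\in\wedge^2V^*_\CC\otimes I.
\end{equation}
\par
If $\ev(\eta)=0$, then $P_0$ lifts to $\omega_0+\varepsilon\eta$, and
$\eta\in\hh$ by Lemmas \ref{transform}, \ref{chern} and \ref{hodge}. So $\ev$
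has rank at least $28-8=20$. By our hypothesis, $\ev$ is surjective and its
kernel is exactly $\hh$.
\par
Suppose that $P_0$ has been lifted to $P_m$ over $(R_m,\omega_m)$, and let $I$
be the kernel of $R_{m+1}\to R_m$. By (\ref{affine}) and surjectivity, there is
$\eta\in\wedge^2V^*_\CC\otimes I$ with $o(\omega_{m+1}+\eta)=0$. Then $P_m$
lifts to $\omega_{m+1}+\eta$, and the same three lemmas give
$\eta\in\hh\otimes I$. Hence $\ev(\eta)=0$ and $o(\omega_{m+1})=0$. By
induction we obtain a compatible system of complexes $P_m$, and Lemma \ref{alg}
applies to the $\GG(P_m)$.
\end{proof}

\section{A determinant of theta series}\label{theta}
By Propositions \ref{bound} and \ref{deform}, it remains to find
$Z^{(1)},Z^{(2)}$ for which the map $\Phi$ in (\ref{Phi}) is injective.
\par
Let us compute $g(w')f(w)k$ by (\ref{hom}). For $f$ we take $\Gamma_1$ as the
set of representatives of $\Gamma/\Gamma_2$. The two summation indices then
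combine to one index in $\Gamma/M$, which we represent by $v\in N$:
\[
f(w)k=\sum_{v\in N}k(v)\,\ee\bigl(\tfrac12q_{12}(m)+w(m)\bigr)\epsilon_v,\qquad
m=p_2v-p_1v.
\]
For $g$ we take $M$ as the set of representatives of $\Gamma/\Gamma_3$:
\[
g(w')\epsilon_v=\sum_{v'\in M}\varphi(v')\,
\ee\bigl(\tfrac12q_{23}(m')+w'(m')\bigr),\qquad m'=v'-p_2v.
\]
The element $y=v'-v$ runs over $\Gamma$, and $k(v)=-k(y)$,
$\varphi(v')=\varphi(y)$. In each summand of $V$ we have $p_2y=\re y$ and
$p_1y=\re y-\cot\beta\,\im y$, so $m'=\re y$ and $m=-\cot\beta\,\im y$.
Identifying $T_0^*X$ with $M\otimes\CC$, we obtain
\[
\Phi(k)=4\pi^2\sum_{y\in\Gamma}\varphi(y)k(y)\,(m'\wedge m)\,
\exp\Bigl(\pi i\sum_\nu\cot\beta\,\bigl(Z[\re y]+Z[\im y]\bigr)\Bigr).
\]
\par
Write $y=(a,\delta b)$ with $a,b\in\ZZ[\zeta]$, and
$\sigma_\nu(\delta)=i\delta_\nu$. By Lemma \ref{groups},
$\varphi(y)=\varphi(a)$ and $k(y)=k(b)$ depend on the residues modulo $\delta$.
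We have $L_4=\RR^2\oplus\RR^2$, and the component of $m'\wedge m$ in the
exterior square of the $\nu$-th summand is
$-\delta_\nu\cot\beta_\nu\,\re\sigma_\nu(\bar ab)$. In each summand,
\[
Z[\re y]+Z[\im y]=Z_{11}|a|^2+Z_{22}\delta_\nu^2|b|^2-2Z_{12}\delta_\nu\im(\bar ab).
\]
For real numbers $u>0$ and $t>u/2$ we choose
\[
Z^{(\nu)}=\frac{i\tan\beta_\nu}{\pi}
\begin{pmatrix}t&u_\nu/(2\delta_\nu)\\ u_\nu/(2\delta_\nu)&t/\delta_\nu^2\end{pmatrix},
\qquad u_1=u,\quad u_2=0.
\]
These matrices have positive imaginary parts. Up to non-zero constants, the two
components of $\Phi(k)$ just described are
\[
\Theta_\nu(k)=\sum_{a,b\in\ZZ[\zeta]}\varphi(a)k(b)\,\re\sigma_\nu(\bar ab)\,
\exp\bigl(-t\|a\|^2-t\|b\|^2+u\im\sigma_1(\bar ab)\bigr),
\]
where $\|a\|^2=|\sigma_1a|^2+|\sigma_2a|^2$. Let $k_1=\varphi$, and let $k_2$
be the odd function with $k_2(1)=0$ and $k_2(3)=1$. We show that
$\det(\Theta_\nu(k_l))_{\nu,l}\ne0$ for suitable $u$ and $t$.
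\par
Put $\tau=-\zeta^2-\zeta^3$ and $\tau'=1-\tau$. Then $\sigma_1(\tau)$ is the
golden ratio, $|\sigma_1(\tau')|<1$, and $\tau\equiv\tau'\equiv3$ modulo
$\delta$. For $a\ne0$, the number $\|a\|^2$ is the trace of the totally
positive element $a\bar a\in\oo$, so it is an integer $\ge2$. It is $2$ only if
$a\bar a=1$, and it is $3$ only if $a\bar a$ is $\tau^2$ or $\tau'^2$. By
Kronecker's theorem, the elements with $\|a\|^2=2$ are the $\pm\zeta^j$, and
those with $\|a\|^2=3$ are the $\pm\tau\zeta^j$ and $\pm\tau'\zeta^j$. For
$c\in\oo$ put
\[
\Psi_\nu(c)=\sigma_\nu(c)\sum_{j=0}^4\re\sigma_\nu(\zeta^j)\,
\cosh\bigl(u\,\sigma_1(c)\im\sigma_1(\zeta^j)\bigr).
\]
For fixed $u$ and $t\to\infty$, we then have
\[
e^{4t}\Theta_\nu(k_1)\to20\,\Psi_\nu(1),\qquad
e^{5t}\Theta_\nu(k_2)\to20\bigl(\Psi_\nu(\tau)+\Psi_\nu(\tau')\bigr).
\]
As $u\to\infty$, the terms $j=1,4$ dominate $\Psi_\nu(c)$ for $c\ne0$, so
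\[
\Psi_\nu(c)\sim\sigma_\nu(c)\,\re\sigma_\nu(\zeta)\,e^{us_1|\sigma_1(c)|}.
\]
Since $\re\sigma_1(\zeta)\re\sigma_2(\zeta)=-1/4$ and
$\sigma_2(\tau)-\sigma_1(\tau)=-\sqrt5$, it follows that
\[
\det\begin{pmatrix}\Psi_1(1)&\Psi_1(\tau)+\Psi_1(\tau')\\
\Psi_2(1)&\Psi_2(\tau)+\Psi_2(\tau')\end{pmatrix}
\sim\frac{\sqrt5}{4}\,e^{us_1(1+\sigma_1(\tau))}.
\]
We fix $u$ so large that this determinant is non-zero, and then we take $t$
large. For this choice $\det(\Theta_\nu(k_l))\ne0$, so $\Phi$ is injective.
This proves Theorem \ref{main}.

\begin{thebibliography}{BBP}

\bibitem[BBP]{BBP} O. Ben-Bassat, J. Block and T. Pantev,
\emph{Non-commutative tori and Fourier--Mukai duality},
Compos. Math. 143 (2007), 423--475.

\bibitem[Bl]{Bl} S. Bloch, \emph{Semi-regularity and de Rham cohomology},
Invent. Math. 17 (1972), 51--66.

\bibitem[BF]{BF} R.-O. Buchweitz and H. Flenner, \emph{A semiregularity map for
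modules and applications to deformations}, Compositio Math. 137 (2003),
135--210.

\bibitem[De]{De} P. Deligne, \emph{Hodge cycles on abelian varieties} (notes by
J. S. Milne), Lecture Notes in Math. 900, Springer, 1982, 9--100.

\bibitem[Fu]{Fu} K. Fukaya, \emph{Mirror symmetry of abelian varieties and
multi-theta functions}, J. Algebraic Geom. 11 (2002), 393--512.

\bibitem[Li]{Li} M. Lieblich, \emph{Moduli of complexes on a proper morphism},
J. Algebraic Geom. 15 (2006), 175--206.

\bibitem[Man]{Man} Yu. I. Manin, \emph{Mirror symmetry and quantization of
abelian varieties}, Progr. Math. 195, Birkh\"auser, 2001, 231--254.

\bibitem[Ma1]{Ma1} E. Markman, \emph{Cycles on abelian $2n$-folds of Weil type
from secant sheaves on abelian $n$-folds}, arXiv:2502.03415.

\bibitem[Ma2]{Ma2} E. Markman, \emph{Secant sheaves on abelian $n$-folds with
real multiplication and Weil classes on abelian $2n$-folds with complex
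multiplication}, arXiv:2509.23079.

\bibitem[Mi]{Mi} J. S. Milne, \emph{On the Hodge, Tate, and standard
conjectures for abelian varieties}, arXiv:2612.32557.

\bibitem[Mu]{Mu} S. Mukai, \emph{Semi-homogeneous vector bundles on an abelian
variety}, J. Math. Kyoto Univ. 18 (1978), 239--272.

\bibitem[O1]{O1} OpenAI, \emph{The rational Hodge conjecture for CM abelian
varieties}, preprint, 2026.

\bibitem[O2]{O2} OpenAI, \emph{Algebraicity of Weil classes on split abelian
eightfolds}, preprint, 2026.

\bibitem[Pe]{Pe} A. Perry, \emph{The semiregularity theorem for equivariant
noncommutative varieties}, arXiv:2604.00511.

\bibitem[PZ]{PZ} A. Polishchuk and E. Zaslow, \emph{Categorical mirror
symmetry: the elliptic curve}, Adv. Theor. Math. Phys. 2 (1998), 443--470.

\bibitem[Pr]{Pr} J. P. Pridham, \emph{Semiregularity as a consequence of
Goodwillie's theorem}, Forum Math. Sigma 12 (2024); arXiv:1208.3111.

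\bibitem[Sc1]{Sc1} C. Schoen, \emph{Hodge classes on self-products of a variety
with an automorphism}, Compositio Math. 65 (1988), 3--32.

\bibitem[Sc2]{Sc2} C. Schoen, \emph{Addendum to: Hodge classes on self-products
of a variety with an automorphism}, Compositio Math. 114 (1998), 329--336.

\bibitem[So]{So} Y. Soibelman, \emph{Quantum tori, mirror symmetry and
deformation theory}, arXiv:math/0011162.

\bibitem[We]{We} A. Weil, \emph{Abelian varieties and the Hodge ring},
Collected Papers III, Springer, 1979, 421--429.

\end{thebibliography}

\end{document}
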